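\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\MUG}{MU^{((G))}}
\newcommand{\MUR}{MU_{\mathbb{R}}}
\newcommand{\BPR}{BP_{\mathbb{R}}}
\newcommand{\Sq}{\mathrm{Sq}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title{Norms of Real Bordism Detect Every Stable Homotopy Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every nonzero element of the stable homotopy groups of spheres has nonzero Hurewicz image in the fixed points of the norm $\MUG$ of Real bordism, for a suitable finite abelian group $G$. A $p$-primary class in stem $k$ and Adams filtration $s$ is detected once the $p$-rank of $G$ reaches $s+\log_p(k+s)$. A single group of order $8$ detects all $2$-primary classes of Adams filtration at most two, including Mahowald's $\eta_j$-family. For $G=C_2$, we bound the Hurewicz image in every homotopy fixed point filtration and determine it in filtrations at most six.
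\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

The solution of the Kervaire invariant problem by Hill, Hopkins, and Ravenel \cite{HHR} showed that group actions on smash powers of $MU$ recover torsion which $MU$ itself does not see. For a finite group $G$ with a chosen subgroup $C_2$, let $\MUG=N_{C_2}^G\MUR$ be the norm of the Real bordism spectrum. We say that $G$ \emph{detects} $x\in\pi_*\Sp$ if $x$ has nonzero image under the Hurewicz map
$$\pi_*\Sp\longrightarrow\pi_*(\MUG)^G.$$
Li, Shi, Wang, and Xu found three families that are always detected.

\begin{thm}[{Li--Shi--Wang--Xu \cite{LSWX}}]\label{thm:LSWX}
The group $C_2$, and hence every finite group containing it, detects the Hopf elements, the Kervaire classes, and the $\bar\kappa$-family.
\end{thm}

They proposed finding further detection theorems for larger groups. The group $C_4$ also detects $\epsilon$ and $\kappa$ \cite{HHRC4}. The orientations of Hahn and Shi \cite{HS} show that a finite subgroup $G$ of a Morava stabilizer group containing the central $C_2$ detects whatever $E_n^{hG}$ does. At height two, this connects the problem with the Hurewicz image of $tmf$, which was computed by Behrens, Mahowald, and Quigley \cite{BMQ}. In the opposite direction, Hill \cite{Hill} proved that no cyclic $2$-group detects $\eta^3$.

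All of these groups have $2$-rank one. Our main theorem says that nothing escapes detection when the rank grows. Write $\rk_pG$ for the largest rank of an elementary abelian $p$-subgroup of $G$.

\begin{thm}[Detection Theorem for $\MUG$]\label{thm:main}
Let $p$ be any prime, and let $x\in\pi_k\Sp$ be a nonzero $p$-power torsion class of mod $p$ Adams filtration $s$. Then $x$ is detected by every finite group $G\supset C_2$ with
$$\rk_pG\ \geq\ s+\lfloor\log_p(k+s)\rfloor.$$
\end{thm}

For example, $C_2^5$ detects $\eta^3$. At $p=2$, Adams's vanishing line \cite{AdamsPer} gives $s\leq(k+3)/2$. The Hurewicz map is therefore injective on the $2$-primary $k$-stem, $k>0$, as soon as $\rk_2G\geq k/2+\log_2k+4$. For each $k$, all sufficiently large symmetric groups detect every nonzero element of $\pi_k\Sp$. The theorem also has a version at the level of spectra.

\begin{cor}\label{cor:retract}
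Let $G_1,G_2,\ldots$ be finite groups containing $C_2$ whose $p$-ranks are unbounded. After $p$-completion, the unit map
$$\Sp\longrightarrow\prod_n\,(MU^{((G_n))})^{G_n}$$
admits a retraction.
\end{cor}

In particular, if the cyclic groups in the detection tower of \cite{LSWX} are replaced by $C_2\subset C_2^2\subset\cdots$, then the sphere splits off the limit of the tower after $2$-completion. By Hill's theorem, this is false for the cyclic tower.

If the exponent of the group is allowed to grow, the logarithmic term can be removed, and the Adams filtration can be replaced by the Adams--Novikov filtration, which is no larger.

\begin{thm}\label{thm:ANSS}
Let $x\in\pi_k\Sp$ be a nonzero $p$-power torsion class of Adams--Novikov filtration $s$. Then $C_2\times(\Z/p^n)^s$ detects $x$ for all sufficiently large $n$.
\end{thm}

In Theorem~\ref{thm:LSWX}, the group does not depend on the stem. We obtain the same uniformity on the entire Adams $2$-line.

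\begin{thm}[Detection Theorem for the $2$-line]\label{thm:twoline}
Suppose that $G$ contains a Klein four-group acting freely on $G/C_2$, as $G=C_2^3$ does. Then $G$ detects every class of mod $2$ Adams filtration at most two. In particular, it detects all of Mahowald's classes $\eta_j\in\pi_{2^j}\Sp$ \cite{Mah}.
\end{thm}

Finally, we return to $G=C_2$, where $\MUR$ and $\BPR$ detect the same classes. Give $\pi_k\BPR^{C_2}\cong\pi_k\BPR^{hC_2}$ the filtration of the homotopy fixed point spectral sequence. Let $\mathcal H_k^f$ be the $f$th graded piece of the Hurewicz image.

\begin{thm}[Detection Theorem for $\BPR$]\label{thm:C2}
Let $k>0$. Then $\mathcal H^0_k=0$, and the following hold.
\begin{enumerate}
\item Let $n\geq1$ and $2^n-1\leq f\leq2^{n+1}-2$. The group $\mathcal H_k^f$ has order at most two, and it vanishes unless
$$k\equiv f\pmod{2^{n+2}}\qquad\text{and}\qquad k\equiv-f\pmod{2^n-1}.$$
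\item For $f\leq6$, the group $\mathcal H_k^f$ is nonzero exactly when $(f,k)$ is one of
$$(1,8i+1),\quad(2,8i+2),\quad(3,3),\quad(4,192i+20),\quad(6,48i+6),\qquad i\geq0.$$
\end{enumerate}
\end{thm}

Part (2) adds infinite periodic families to Theorem~\ref{thm:LSWX}. Part (1) shows how sparse the image is; for instance, $C_2$ detects no $\eta_j$ with $j\geq3$. Unlike the preceding results, Theorem~\ref{thm:C2} is deduced from existing computations, chiefly those of Hu--Kriz \cite{HK} and \cite{BMQ}. The first height two classes in it go back to Mahowald and Rezk \cite{MR}.

We now describe the proof of Theorem~\ref{thm:main}. Let $V\subset G$ be elementary abelian of rank $r$. In small positive degrees, the homology of $\MUG$ is induced from subgroups of $V$ of small rank $d$, because a monomial of small degree involves few smash factors. We deduce that a class killed by the Hurewicz map is assembled, in a range, from transfers out of these subgroups. Each of the remaining $r-d$ cyclic factors contributes a transfer that raises Adams filtration. The main point is that the extensions between different isotropy types lose none of this gain.

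Several ingredients are borrowed. We use the thick subcategories of induced objects studied by Mathew, Naumann, and Noel \cite{MNN}. That iterated transfers raise Adams filtration is classical, and underlies Singer's algebraic transfer \cite{Singer}. In Section~\ref{sec:norms}, we use the norm to split geometric fixed points on homotopy groups; see Balderrama \cite{Bal} for Kahn--Priddy theorems obtained from the norm. The instability argument in that section is close to the work of Kuhn and McCarty \cite{KM}. A related dependence on rank, for the classes $v_n$, occurs in iterated topological Hochschild homology \cite{Veen, Zha}.

We do not determine $\mathcal H^f_k$ for $f\geq7$, and we do not claim that the bound in Theorem~\ref{thm:main} is optimal. Theorems~\ref{thm:LSWX} and~\ref{thm:twoline} answer the following question for $s\leq2$. We have not been able to settle it for $s\geq3$.

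\begin{ques}
Does $C_2^{s+1}$ detect every class of mod $2$ Adams filtration at most $s$, regardless of its stem?
\end{ques}

\subsection{Summary of the contents}
Section~\ref{sec:background} fixes conventions. Section~\ref{sec:isotropy} contains the transfer estimate and the resulting factorization of the unit map. Section~\ref{sec:free} treats Adams--Novikov filtration, and Section~\ref{sec:norms} treats the norms of $H\F_2$ in ranks one and two. The theorems above are deduced in Section~\ref{sec:detection}.

\section{Adams Filtrations and Norms}\label{sec:background}

\subsection{Adams filtrations}
Fix a prime $p$. Put $H=H\F_p$, and write $H_*$ for mod $p$ homology. Let $I$ be the fiber of $\Sp\to H$, and let $I^s$ be its $s$th smash power. A map $X\to Y$ has \emph{Adams filtration at least $s$} if it lifts to $I^s\wedge Y$. Adams--Novikov filtration is defined in the same way from the fiber $I_{MU}$ of $\Sp\to MU$. We use four standard facts.
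\begin{enumerate}
\item[(A1)] A map that is zero on $H_*$ has Adams filtration at least one. A composite of maps of filtrations at least $s$ and $s'$ has filtration at least $s+s'$.
\item[(A2)] Suppose that $\Lambda$ has a finite filtration with $s$ layers, each an $H$-module. Then $I^s\wedge\Lambda\to\Lambda$ is null. Hence every map into $\Lambda$ of Adams filtration at least $s$ is null.
\item[(A3)] The spectra $\Sp/I^s$ are connective with finite homotopy groups, and their limit is $\Sp^\wedge_p$.
\item[(A4)] A map that is zero on $MU_*$ raises the Adams--Novikov filtration of homotopy classes by at least one. Indeed, $MU\wedge I_{MU}^s$ is a free $MU$-module, so the map remains zero on $MU_*$ after smashing with $I_{MU}^s$.
\end{enumerate}

\subsection{Equivariant conventions}
A \emph{Borel $\Gamma$-spectrum} is a functor from $B\Gamma$ to the $\infty$-category of spectra. Other equivariant spectra are genuine. For any homomorphism $\Gamma\to G$ there is a unital map
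\begin{equation}\label{eq:restrict}
(\MUG)^G\longrightarrow(\MUG)^{h\Gamma},
\end{equation}
so it suffices to detect a class in the target.

For a subgroup $U$ of an abelian group $V$, the geometric fixed points $\Phi^U$ take values in genuine $V/U$-spectra. If $V=B\times B'$ and $Y$ is a $B$-spectrum, there are natural equivalences
\begin{equation}\label{eq:norm}
\Phi^{B'}N_B^VY\simeq Y,\qquad\Phi^BN_B^VY\simeq N_e^{V/B}\Phi^BY,
\end{equation}
where the first uses $V/B'\cong B$. See \cite[Section~9]{BH} and \cite[Theorem~1.1]{MSZ}.

\section{The Isotropy Filtration}\label{sec:isotropy}

Throughout this section, $V$ is an elementary abelian $p$-group of rank $r$, and $0\leq d\leq r$.

\subsection{Filtered spectra}
A filtered spectrum is a sequence $\cdots\to M(j-1)\to M(j)\to\cdots$ indexed by $\Z$. Its graded pieces are $\gr_jM=M(j)/M(j-1)$.

\begin{lem}\label{lem:filtered}
Let $M_r\to M_{r-1}\to\cdots\to M_0$ be maps of filtered spectra, each of which is zero on $H_*\gr_j$ for all $j$. Suppose that $M_0$ is zero in negative degrees and constant with value $\Lambda$ in degrees $j\geq0$. Then $M_r(d)\to\Lambda$ has Adams filtration at least $r-d$.
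\end{lem}

\begin{proof}
We use the Day convolution product $\otimes$ of filtered spectra \cite[Section~3]{Lurie}. Let $\mathbf 1[a]$ be $\Sp$ in degrees $\geq a$ and zero otherwise, so that $\mathbf 1=\mathbf 1[0]$ is the unit. Let $Q=\mathbf 1/\mathbf 1[1]$. Then $Q\otimes M$ is $\gr M$ with zero structure maps, and
$$[M',\,H\wedge Q\otimes M]\cong\prod_j\,[\gr_jM',\,H\wedge\gr_jM].$$
Let $J$ be the fiber of $\mathbf 1\to H\wedge Q$. By hypothesis, each $M_i\to M_{i-1}$ lifts to $J\otimes M_{i-1}$. Hence $M_r\to M_0$ lifts to $J^{\otimes r}\otimes M_0=J^{\otimes r}\wedge\Lambda$. It remains to show that $J^{\otimes r}(d)\to\Sp$ has Adams filtration at least $r-d$.

The filtered spectrum $J$ is $0\to I\to\Sp=\Sp=\cdots$, with $I$ in degree zero. The $H$-module map $H\wedge I\to H$ is null, so
$$H\wedge J\simeq(H\wedge\mathbf 1[1])\vee(H\wedge I\wedge Q)$$
as filtered $H$-modules. Therefore $H\wedge J^{\otimes r}$ is the wedge of $H\wedge\mathbf 1[r]$ and an object of the form $Q\otimes Z$. The first summand vanishes in degrees below $r$, and the second has zero structure maps. Thus each of the $r-d$ maps
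$$J^{\otimes r}(d)\to J^{\otimes r}(d+1)\to\cdots\to J^{\otimes r}(r)$$
is zero on $H_*$. The map to $\Sp$ factors through their composite, so (A1) applies.
\end{proof}

\subsection{The transfer estimate}

\begin{df}
A Borel $V$-spectrum is \emph{$d$-induced} if it lies in the thick subcategory generated by the objects $V_+\wedge_UY$, where $U\subset V$ has rank at most $d$ and $Y$ is a Borel $U$-spectrum.
\end{df}

\begin{prop}\label{prop:transfer}
Let $X$ be $d$-induced, and let $X\to\Lambda$ be an equivariant map to a spectrum with trivial action. Then the composite $X^{hV}\to X\to\Lambda$ has Adams filtration at least $r-d$.
\end{prop}

\begin{proof}
Write $bY=F(EV_+,Y)$ for the cofree genuine spectrum associated to a Borel $V$-spectrum $Y$. Let $\cF_j$ be the family of subgroups of rank at most $j$, which is empty for $j<0$. Choose a complete flag $e=V_0\subset\cdots\subset V_r=V$, and put
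$$M_i(j)=(E\cF_{j+}\wedge b\Lambda)^{V_i}.$$
Restriction gives maps of filtered spectra $M_r\to\cdots\to M_0$, and $M_0$ has the form required in Lemma~\ref{lem:filtered}.

The functor $b$ is exact, and it commutes with coinduction, which agrees with induction. The space $E\cF_d$ is $U$-contractible for $U\in\cF_d$. It follows that $E\cF_{d+}\wedge bX\to bX$ is an equivalence. The map in the statement therefore factors as
$$X^{hV}\simeq(E\cF_{d+}\wedge bX)^V\longrightarrow M_r(d)\longrightarrow M_0(d)=\Lambda.$$
By Lemma~\ref{lem:filtered}, it suffices to prove that $\gr_jM_i\to\gr_jM_{i-1}$ is zero on $H_*$.

For $U\subset V$, let $E[U]$ be the cofiber of $E\mathcal P_{U+}\to E(V/U)_+$, where $\mathcal P_U$ is the family of proper subgroups of $U$. Its $U$-fixed points are $S^0$, and its fixed points for all other subgroups are contractible. Checking on fixed points gives
$$E\cF_{j+}/E\cF_{j-1+}\simeq\bigvee_{\rk U=j}E[U],$$
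and our map splits accordingly. If $U\not\subset V_{i-1}$, the target summand is zero. If $U\subset V_{i-1}$, the Adams isomorphism identifies the map on the $U$-summands with the transfer
\begin{equation}\label{eq:transfer}
Y_{h(V_i/U)}\longrightarrow Y_{h(V_{i-1}/U)},\qquad Y=\Phi^Ub\Lambda.
\end{equation}

Choose a retraction $q\colon V_i\to V_{i-1}$, with kernel $C\cong\Z/p$. The Borel completion map
$$q^*F(EV_{i-1+},\Lambda)\longrightarrow F(EV_{i+},\Lambda)$$
is a map of $V_i$-spectra which is an equivalence after restriction to $V_{i-1}$. On $\Phi^U$, it thus induces an equivalence of Borel $V_i/U$-spectra. Geometric fixed points commute with inflation, so the action of $V_i/U=(V_{i-1}/U)\times C$ on $Y$ is pulled back from the first factor. Hence \eqref{eq:transfer} is the smash product of $Y_{h(V_{i-1}/U)}$ with the transfer $\tr\colon\Sigma^\infty BC_+\to\Sp$. This last map has degree $p$ on the bottom cell, so it is zero on $H_*$.
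\end{proof}

\subsection{Factoring the unit}

\begin{thm}\label{thm:factor}
Let $s\geq1$ and $k\geq0$. Let $A$ be a connective Borel $V$-spectrum with equivariant maps $\Sp\to A\to H$ whose composite is the unit; the actions on $\Sp$ and $H$ are trivial. Suppose that, for $t\leq k+s$, the $V$-module $H_t(A/\Sp)$ is a direct sum of modules induced from subgroups of rank at most $d$. If $r\geq s+d$, then the canonical map
$$\Sp\longrightarrow\tau_{\leq k}(\Sp/I^{s+1})$$
factors through $\Sp\to A^{hV}$.
\end{thm}

\begin{proof}
Put $N=k+s-1$. For a spectrum $Y$, define
$$L(Y)=\lim_{\emptyset\neq T\subset\{1,\ldots,s\}}\tau_{\leq N}(H^{\wedge T}\wedge Y),$$
where the maps in the punctured cube insert units. There is a natural map $Y\to L(Y)$. By functoriality, $L$ also acts on Borel spectra.

A limit over this punctured cube has a filtration with $s$ layers. The $a$th layer is the product, over $|T|=a$, of the $(1-a)$-fold suspensions of the values at $T$. Thus $L(Y)$ satisfies the hypothesis of (A2). Without the truncations, the limit would be $(\Sp/I^s)\wedge Y$. The same filtration shows that the fiber of $(\Sp/I^s)\wedge Y\to L(Y)$ has no homotopy below degree $N+1-(s-1)=k+1$. In particular,
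\begin{equation}\label{eq:LI}
\tau_{\leq k}L(I)\simeq\tau_{\leq k}(I/I^{s+1})
\end{equation}
as spectra under $I$.

Let $K$ be the fiber of $\Sp\to A$. The map $A\to H$ gives an equivariant map $K\to I$ over $\Sp$. We claim that $L(K)$ is $d$-induced. By the K\"unneth theorem, each homotopy group of $\tau_{\leq N}(H^{\wedge T}\wedge K)$ is a direct sum of copies of the $V$-modules $H_uK=H_{u+1}(A/\Sp)$ with $u\leq N$. Grouping summands by subgroup, it is a finite sum of modules induced from subgroups of rank at most $d$. The Eilenberg--Mac Lane Borel spectrum of an induced module is induced. The Postnikov tower of $\tau_{\leq N}(H^{\wedge T}\wedge K)$ is finite, so this Borel spectrum is $d$-induced. Hence so is the finite limit $L(K)$.

Apply Proposition~\ref{prop:transfer} to $L(K)\to L(I)$. The map $L(K)^{hV}\to L(I)$ has Adams filtration at least $r-d\geq s$, and is therefore null by (A2). Consequently $K^{hV}\to I\to L(I)$ is null. By \eqref{eq:LI}, the composite
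$$K^{hV}\longrightarrow\Sp^{hV}\longrightarrow\Sp\longrightarrow\tau_{\leq k}(\Sp/I^{s+1})$$
is null as well. The map out of $\Sp^{hV}$ thus extends over the cofiber $A^{hV}$. Since $\Sp\to\Sp^{hV}\to\Sp$ is the identity, this extension is the required factorization.
\end{proof}

\section{Homotopy Fixed Points of Free Abelian Groups}\label{sec:free}

Let $\Gamma=\Z^s$, with basis $\gamma_1,\ldots,\gamma_s$, and let $\Gamma_n=\Gamma/p^n$. The group $\Gamma$ acts on $A_n=MU^{\wedge\Gamma_n}$ by permuting the factors. Since $MU$ is an $E_\infty$-ring, multiplication along the fibers of $\Gamma_{n+1}\to\Gamma_n$ gives unital equivariant maps $A_{n+1}\to A_n$. Define a Borel $\Gamma$-spectrum $K$ by the fiber sequence
$$K\longrightarrow\Sp^\wedge_p\longrightarrow\widehat A:=\lim_n\,(A_n)^\wedge_p.$$

\begin{lem}\label{lem:regular}
The map $K\to\Sp^\wedge_p$ is zero on $MU_*$. For $1\leq j\leq s$, the operator $\gamma_j-1$ is injective on $MU_*K/(\gamma_1-1,\ldots,\gamma_{j-1}-1)$.
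\end{lem}

\begin{proof}
We have $MU_*A_n=MU_*[b_{i,g}\mid i\geq1,\ g\in\Gamma_n]$, with $|b_{i,g}|=2i$. The group translates the index $g$, and the transition maps reduce it modulo $p^n$. The $A_n$ are connective of finite type, and $MU$ has finite skeleta. Hence
$$MU_t\widehat A=\lim_n\,\Z_p\otimes MU_tA_n,$$
with no $\lim^1$ term because the groups are compact. The unit is the inclusion of the constant polynomials. This proves the first assertion, and identifies $MU_{t-1}K$ with the nonconstant part of $MU_t\widehat A$.

The monomials having exactly $m_i$ factors of the form $b_{i,g}$ for each $i$ are indexed by the product of symmetric powers $P_n=\prod_i\mathrm{SP}^{m_i}(\Gamma_n)$. Thus $MU_{t-1}K$ is a finite direct sum of modules
$$\Z_p[[P]]=\lim_n\Z_p[P_n],\qquad P=\prod_i\mathrm{SP}^{m_i}(\Z_p^s),\qquad m:=\sum_im_i>0.$$
Adding all $m$ coordinates defines a continuous map $c\colon P\to\Z_p^s$ with $c(g\cdot y)=mg+c(y)$ for $g\in\Z_p^s$. Let $P'$ be the preimage of a set of representatives for the finite group $\Z_p^s/m$. Since $\Z_p^s$ is torsion free, the action map $\Z_p^s\times P'\to P$ is a continuous bijection of profinite sets, and so a homeomorphism. Therefore
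$$\Z_p[[P]]\cong\Z_p[[P']][[T_1,\ldots,T_s]],$$
where $\gamma_j-1$ acts as $T_j$. The second assertion follows.
\end{proof}

\begin{prop}\label{prop:free}
Let $x\in\pi_k\Sp$ be a nonzero $p$-power torsion class of Adams--Novikov filtration at most $s$. Then $x$ is nonzero in $\pi_kA_n^{h\Gamma}$ for all sufficiently large $n$.
\end{prop}

\begin{proof}
If not, the transition maps show that $x$ vanishes in $\pi_kA_n^{h\Gamma}$ for every $n$. Since $B\Gamma$ is a finite complex, the homotopy groups of $((A_n)^\wedge_p)^{h\Gamma}$ are finitely generated $\Z_p$-modules. Their $\lim^1$ vanishes, so $x$ is zero in $\pi_k\widehat A^{h\Gamma}$. Put $K_j=K^{h\langle\gamma_1,\ldots,\gamma_j\rangle}$. Then $x$ lies in the image on $\pi_k$ of
\begin{equation}\label{eq:chain}
K^{h\Gamma}=K_s\to K_{s-1}\to\cdots\to K_0\to\Sp^\wedge_p.
\end{equation}
There are equivariant fiber sequences
$$K_j\longrightarrow K_{j-1}\xrightarrow{\ \gamma_j-1\ }K_{j-1}.$$
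By induction on $j$, Lemma~\ref{lem:regular} shows that $K_j\to K_{j-1}$ is zero on $MU_*$, and that $MU_*K_j$ is a shift of $MU_*K/(\gamma_1-1,\ldots,\gamma_j-1)$. All $s+1$ maps in \eqref{eq:chain} are thus zero on $MU_*$. By (A4), $x$ vanishes in
$$\pi_k\big((\Sp/I_{MU}^{s+1})\wedge\Sp^\wedge_p\big)=\pi_k(\Sp/I_{MU}^{s+1})\otimes\Z_p.$$
Since $x$ is $p$-power torsion, it already vanishes in $\pi_k(\Sp/I_{MU}^{s+1})$. This contradicts the assumption on its filtration.
\end{proof}

\section{The Norms of $H\F_2$ in Ranks One and Two}\label{sec:norms}

In this section $p=2$. For a finite group $B$, let $F_B$ be the fiber of the unit $\Sp\to N_e^BH$ in genuine $B$-spectra. We write $\mathcal A^*$ for the Steenrod algebra and $\mathcal A_*$ for its dual.

\subsection{Rank one}

\begin{prop}\label{prop:rankone}
If $B$ has order two, then the composite $(F_B)^B\to(F_B)^e\to\Sp$ has Adams filtration at least two.
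\end{prop}

\begin{proof}
Put $\bar A=(N_e^BH)/\Sp=\Sigma F_B$ and $\bar H=H/\Sp=\Sigma I$. Multiplication induces a map $\mu\colon\bar A^e\to\bar H$ over $\Sigma\Sp$. It suffices to show that $\bar A^B\to\bar A^e\to\bar H$ is zero on $H_n$. We may assume that $n>0$.

Let $z\in H_n(\bar A^B)=\pi_n^B(H\wedge\bar A)$, where $H$ is inflated from the trivial group. Its underlying class $z^e\in(\mathcal A_*\otimes\mathcal A_*)_n$ is a symmetric tensor. Its geometric fixed points form a class $y\in H_n\bar H=\mathcal A_n$.

Let $\theta\in\mathcal A^m$ with $m>0$, and let $\rho$ be the regular representation of $B$. Since $\theta$ factors through $\bar H$, the composite
$$N_e^BH\xrightarrow{N\theta}S^{m\rho}\wedge N_e^BH\longrightarrow S^{m\rho}\wedge F(EB_+,H)$$
factors through $\bar A$. The second map here is multiplication. Evaluation on $z$ gives a class
$$c(\theta)\in\pi_n^B\big(S^{m\rho}\wedge F(EB_+,H)\big)\cong H^{2m-n}(B;\F_2).$$
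On geometric fixed points, multiplication is the Tate-valued Frobenius $H\to H^{tB}\simeq\prod_i\Sigma^iH$, whose components are the operations $\Sq^i$ \cite[Theorem~IV.1.15]{NS}. The image of $c(\theta)$ in $\widehat H^{2m-n}(B;\F_2)=\F_2$ is therefore $\langle y,\Sq^{n-m}\theta\rangle$. If $2m<n$, then $c(\theta)=0$. If $2m=n$, then $c(\theta)$ equals its underlying value $\langle z^e,\theta\otimes\theta\rangle$. We conclude that
\begin{align}
\langle y,\Sq^{n-m}\theta\rangle&=0&&\text{if }0<2m<n,\label{eq:unstable}\\
\langle y,\Sq^m\theta\rangle&=\langle z^e,\theta\otimes\theta\rangle&&\text{if }2m=n.\label{eq:diagonal}
\end{align}

Suppose that $n=2m$, and expand $\Sq^m\theta$ in the admissible basis. Apart from $\Sq^n$, every admissible monomial of degree $n$ has the form $\Sq^i\theta'$ with $0<|\theta'|<i$. These pair trivially with $y$, by \eqref{eq:unstable}. To see that $\Sq^n$ does not occur, act on $t^{-1}\in\F_2[t^{\pm1}]$, where $|t|=1$. If $0<|\theta'|\leq i$, then $\theta'(t^{-1})$ is a multiple of $t^{|\theta'|-1}$, which is killed by $\Sq^i$. So $\Sq^m\theta$ and all the other admissible monomials kill $t^{-1}$, whereas $\Sq^nt^{-1}=t^{n-1}$. By \eqref{eq:diagonal}, we obtain $\langle z^e,\theta\otimes\theta\rangle=0$.

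Thus $z^e$ has no diagonal terms with respect to a homogeneous basis of $\mathcal A_*$. The same holds trivially when $n$ is odd. Being symmetric, $z^e$ is a sum of tensors $a\otimes a'+a'\otimes a$, and these are killed by $\mu$.
\end{proof}

\subsection{Rank two}
Let $V$ be the Klein four-group, with subgroups $B_1,B_2,B_3$ of order two.

\begin{lem}\label{lem:section}
Let $B\neq B'$ be subgroups of order two, and let $k>0$. For each $z\in\pi_k^{V/B'}\Phi^{B'}F_V$, there is a class $T_B(z)\in\pi_k^VF_V$ with the following properties.
\begin{enumerate}
\item $\Phi^{B'}T_B(z)=z$.
\item The underlying class of $T_B(z)$ is zero.
\item If $\Phi^{V/B'}z=0$, then $\Phi^BT_B(z)=0$ in $\pi_k^{V/B}\Phi^BF_V$.
\end{enumerate}
Moreover, $\pi_k^BF_B\to\pi_k\Phi^BF_B$ is surjective.
\end{lem}

\begin{proof}
The norm preserves the zero object. Applying $N_B^V$ to $F_B\to\Sp\to N_e^BH$, together with its null-homotopy, therefore gives a map $N_B^VF_B\to F_V$. By \eqref{eq:norm}, applying $\Phi^{B'}$ recovers the original fiber sequence. So this map induces an equivalence $F_B\simeq\Phi^{B'}F_V$, and we may regard $z$ as a $B$-map $S^k\to F_B$. Let $\sigma$ be the sign representation of $V$ with kernel $B$, and define $T_B(z)$ to be
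$$S^k\hookrightarrow S^{k+k\sigma}=N_B^VS^k\xrightarrow{Nz}N_B^VF_B\longrightarrow F_V.$$
The first map is an equivalence on $B'$-fixed points, and it is nonequivariantly null. This gives (1) and (2). Part (3) follows from the second equivalence in \eqref{eq:norm}. The same construction, applied to $N_e^B$ and $I\to\Sp\to H$, proves the last assertion.
\end{proof}

\begin{prop}\label{prop:ranktwo}
Let $k>0$. If $x\in\pi_k\Sp$ maps to zero in $\pi_k^VN_e^VH$, then $x$ has Adams filtration at least three.
\end{prop}

\begin{proof}
Lift the inflation of $x$ to $y\in\pi_k^VF_V$. Using Lemma~\ref{lem:section}, put
$$y_1=y-T_{B_3}(\Phi^{B_1}y),\qquad y_2=y_1-T_{B_1}(\Phi^{B_2}y_1).$$
We have $\Phi^{B_1}y_1=0$, and hence $\Phi^Vy_1=0$. By parts (1) and (3) of the lemma, both $\Phi^{B_1}y_2$ and $\Phi^{B_2}y_2$ vanish. By part (2), the underlying class of $y_2$ still maps to $x$.

Let $B=B_3$ and $\cF=\{e,B\}$. The spectrum $(\widetilde E\cF\wedge F_V)^V$ is the homotopy pullback of
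$$(\Phi^{B_1}F_V)^{V/B_1}\longrightarrow\Phi^VF_V\longleftarrow(\Phi^{B_2}F_V)^{V/B_2}.$$
Both arrows are surjective on $\pi_{k+1}$, by the last assertion of Lemma~\ref{lem:section}. The Mayer--Vietoris sequence then shows that $y_2$ vanishes in the pullback. Hence $y_2$ lifts to
$$(E\cF_+\wedge F_V)^V\simeq\big((F_V)^B\big)_{hC},$$
where we write $V=B\times C$. Under this equivalence, restriction to $B$ is the transfer for $C$.

As a $B$-spectrum with Borel $C$-action, $N_e^VH$ is $N_e^BH\wedge N_e^BH$ with the factors interchanged. Multiplication in the commutative ring $N_e^BH$ therefore induces a $C$-equivariant map $(F_V)^B\to(F_B)^B$ over $\Sp^B$, with trivial action on the target. By naturality of the transfer, $x$ lies in the image on $\pi_k$ of
$$BC_+\wedge(F_B)^B\xrightarrow{\tr\wedge1}(F_B)^B\longrightarrow\Sp.$$
The first map is zero on $H_*$, and the second has Adams filtration at least two by Proposition~\ref{prop:rankone}.
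\end{proof}

\section{Detection Theorems}\label{sec:detection}

\subsection{Detection Theorems for $\MUG$}

\begin{thm}\label{thm:MUGfactor}
Let $s\geq1$ and $k\geq0$. If $\rk_pG\geq s+\lfloor\log_p(k+s)\rfloor$, then the canonical map $\Sp\to\tau_{\leq k}(\Sp/I^{s+1})$ factors through the unit of $(\MUG)^G$.
\end{thm}

\begin{proof}
Choose an elementary abelian $p$-subgroup $V\subset G$ of maximal rank. Let $A$ be the Borel $V$-spectrum underlying $\MUG$. It is connective, and its unit is an isomorphism on $\pi_0$. This gives an equivariant unital map $A\to\tau_{\leq0}A\simeq\tau_{\leq0}\Sp\to H$.

The homology of $A$ is a tensor product of copies of $H_*MU=\F_p\oplus H_{>0}MU$, indexed by $G/C_2$. An element $v\in V$ carries the factor indexed by a coset $y$ to the factor indexed by $vy$, preserving degrees. Hence $V$ permutes the summands of
$$H_*(A/\Sp)=\bigoplus_{\emptyset\neq T\subset G/C_2}(H_{>0}MU)^{\otimes T}.$$
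This module is therefore a direct sum of modules induced from the stabilizers $V_T$ of the subsets $T$.

The summand indexed by $T$ vanishes in degrees below $2|T|$. The group $V_T$ acts on $T$ with point stabilizers of order at most two, so $|V_T|\leq2|T|$. Thus, in degrees at most $k+s$, only stabilizers of rank at most $d=\lfloor\log_p(k+s)\rfloor$ occur. Now apply Theorem~\ref{thm:factor} and \eqref{eq:restrict}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $k\geq1$ and $s\geq1$. A class of Adams filtration $s$ is nonzero in $\pi_k(\Sp/I^{s+1})$, so Theorem~\ref{thm:MUGfactor} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:retract}]
Let $R$ be the product in the statement, and put $\Lambda_m=\tau_{\leq m}(\Sp/I^{m+1})$. By (A3), the total homotopy of $\Lambda_m$ is finite, and $\lim_m\Lambda_m=\Sp^\wedge_p$. Write $R$ as a filtered colimit of finite spectra $R_\alpha$. Higher limits of cofiltered systems of finite groups vanish, so $[R,\Lambda_m]=\lim_\alpha[R_\alpha,\Lambda_m]$ is profinite.

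The maps that restrict to the canonical map on $\Sp$ form a closed subset of $[R,\Lambda_m]$. This subset is nonempty by Theorem~\ref{thm:MUGfactor}. By compactness, we can choose such maps compatibly for all $m$. The Milnor sequence lifts them to a map $R\to\Sp^\wedge_p$. Its restriction to $\Sp$ is the completion map, because $\pi_0\Sp^\wedge_p=\lim_m\pi_0\Lambda_m$. Completing at $p$ gives the retraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ANSS}]
For $G=C_2\times\Gamma_n$, the restriction of $\MUG$ to $\Gamma_n$ is $N_e^{\Gamma_n}MU$. Its underlying Borel spectrum is $A_n$. Apply Proposition~\ref{prop:free} and \eqref{eq:restrict}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twoline}]
Stem zero is detected by the underlying spectrum. Let $V$ be the given Klein four-group. By the double coset formula, the restriction of $\MUG$ to $V$ is $N_e^V(MU^{\wedge m})$, where $m$ is the number of $V$-orbits in $G/C_2$. This spectrum maps unitally to $N_e^VH\F_2$, so Proposition~\ref{prop:ranktwo} handles the positive stems. The class $\eta_j$ is represented by $h_1h_j$, and has Adams filtration two.
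\end{proof}

\subsection{Detection Theorem for $\BPR$}
From now on everything is $2$-local. We recall the following from \cite{HK}; see also \cite[Section~3]{LSWX}. The $RO(C_2)$-graded homotopy fixed point spectral sequence of $\BPR$ has
$$E_2=\Z_{(2)}[\bar v_1,\bar v_2,\ldots,u_{2\sigma}^{\pm1},a_\sigma]/(2a_\sigma),\qquad d_{2^{i+1}-1}(u_{2\sigma}^{2^{i-1}})=\bar v_ia_\sigma^{2^{i+1}-1}.$$
For $2^n-1\leq f\leq2^{n+1}-2$, the boundaries in filtration $f$ lie in the ideal $(\bar v_1,\ldots,\bar v_{n-1})$. A basis of $E_\infty$ in this filtration consists of $a_\sigma^f$ and the monomials
\begin{equation}\label{eq:basis}
\bar v_{i_1}\cdots\bar v_{i_j}u_{2\sigma}^la_\sigma^f,\qquad n\leq i_1\leq\cdots\leq i_j,\quad2^{i_1}\mid l.
\end{equation}
In addition, $\BPR\wedge\BPR$ is a finite type wedge of suspensions of $\BPR$ by multiples of the regular representation.

\begin{proof}[Proof of Theorem~\ref{thm:C2}(1)]
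We have $\mathcal H^0_k=0$ because $BP_*$ is torsion free. Let $f\geq1$, and put $\mathfrak p_n=(2,v_1,\ldots,v_{n-1})$. When it is nonzero, the group $H^f(C_2;BP_{k+f})$ is naturally $BP_{k+f}/2$. By \eqref{eq:basis}, $\mathcal H_k^f$ embeds in $BP_{k+f}/\mathfrak p_n$.

The two unit maps $\BPR\to\BPR\wedge\BPR$ agree on the Hurewicz image. By the wedge decomposition, the boundaries of filtration $f$ for $\BPR\wedge\BPR$ also vanish modulo $\mathfrak p_n$. Hence every element of $\mathcal H^f_k$ is primitive in the $BP_*BP$-comodule $BP_*/\mathfrak p_n$. The primitives form the ring $\F_2[v_n]$ \cite[Theorem~4.3.2]{Rav}. A nonzero element of $\mathcal H_k^f$ is therefore $\bar v_n^ju_{2\sigma}^la_\sigma^f$, where $k+f=2j(2^n-1)$ and $2^n\mid l$. Its degree is an integer, so $j(2^n-1)=2l+f$, and thus $k=f+4l$. Both congruences follow.
\end{proof}

For part (2), let $E$ be the Lubin--Tate spectrum of the supersingular elliptic curve over $\F_4$. We use three known computations.
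\begin{enumerate}
\item[(a)] \cite{HS} The spectrum $E$ is Real oriented. The $E_\infty$-page of its $C_2$-homotopy fixed point spectral sequence vanishes in filtrations $f\geq7$. For $3\leq f\leq6$, it is $\F_4[\bar u^{\pm1},u_{2\sigma}^{\pm4}]a_\sigma^f$, where $|\bar u|=1+\sigma$ and $\bar v_2$ acts as a unit multiple of $\bar u^3$.
\item[(b)] \cite{Bauer, BR} In stems congruent to $6$, $20$, or $37$ modulo $48$, the torsion in $\pi_*tmf$ is periodic under $\Delta^8\in\pi_{192}tmf$. It is zero in stems $37$, $133$, and $181$. It consists of multiples of $\bar\kappa^2$ in stem $85$, of $\kappa$ in stems $68$ and $164$, and of $\bar\kappa\,[2\Delta^4]$ in stem $116$. For $j=2,4,6$, there are classes $\nu_j=[\Delta^j\nu]\in\pi_{24j+3}tmf$ with $\nu_j\nu_{8-j}=\Delta^8\nu^2$.
\item[(c)] \cite{BMQ} The Hurewicz image of $tmf$ is zero in stems $24i+3$ with $i>0$. In stems not congruent to $3$ modulo $24$, it contains all the $c_4$-power torsion. In particular, it contains $\Delta^{8i}\bar\kappa$, $\Delta^{8i}\nu^2$, and $\Delta^{8i}\nu\nu_j$.
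\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:C2}(2)]
For $f=1,2$, part (1) allows only $k\equiv f\pmod8$. Adams's classes $\mu_{8i+f}$ are nonzero in $\pi_*KO$ \cite{AdamsJ}, where they have homotopy fixed point filtration $f$. Since $K\mathbb R$ is Real oriented, their images in $\pi_*\BPR^{C_2}$ have filtration at most $f$. By part (1), the filtration is exactly $f$.

For $f=3,4,5,6$, part (1) allows only $k\equiv3,20,37,6\pmod{48}$, respectively. By (a) and the proof of part (1), in these stems $\mathcal H_k^f$ is nonzero exactly when $\pi_k\Sp\to\pi_kE^{hC_2}$ is nonzero. This map factors through the ring map $tmf\to E^{hG_{48}}\to E^{hC_2}$, which sends $\Delta^8$ to a unit. By \cite{LSWX} and (a), the classes $\nu$, $\bar\kappa$, and $\nu^2$ have nonzero images in $\pi_*E^{hC_2}$, in filtrations $3$, $4$, and $6$. By part (1) and (a), the classes $\kappa$ and $\bar\kappa^2$ map to zero.

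The case $f=3$ now follows from (c), and the case $f=5$ follows from (b).

For $f=4$, the classes $\Delta^{8i}\bar\kappa$ account for the stems $192i+20$. The torsion in stems $68$ and $164$ maps to zero because $\kappa$ does. The image of $\bar\kappa\,[2\Delta^4]$ has filtration greater than four, since $2a_\sigma=0$. By (a), there are no nonzero classes of such filtration in stem $116$. Periodicity completes this case.

For $f=6$, the relation $\nu_j\nu_{8-j}=\Delta^8\nu^2$ shows that each $\nu_j$ has nonzero image in $\pi_*E^{hC_2}$. On the integer-graded $E_2$-page, the stem and filtration are congruent modulo four. The image of $\nu_j$ therefore has filtration three. By (a), its product with $\nu$ is nonzero. Together with (c), this realizes every stem $48i+6$.
\end{proof}

\begin{rem}
Suppose that $k$ is a power of two and $\mathcal H^f_k\neq0$. Since $0<f<2^{n+2}$, the first congruence in Theorem~\ref{thm:C2}(1) forces $k=f$. The second then forces $n=1$, so $k\leq2$. Thus $C_2$ detects none of the classes $\eta_j$ with $j\geq3$, while $C_2^3$ detects all of them.
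\end{rem}

\end{document}
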